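# The ε^{2/3} law for vanishing noise under state constraints, and selection of mean field game equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cannarsa, Capuani and Cardaliaguet showed that a state constraint acts on minimizers through a bounded feedback multiplier λ. We prove that this multiplier determines the leading effect of noise. Adding viscosity ε raises the value by ε^{2/3} times an explicit weighted integral of λ^{2/3}, minimized over all optimal paths. No uniqueness, nondegeneracy or convexity of the domain is assumed. It follows that vanishing noise selects among the equilibria of monotone constrained mean field games. We also obtain Buslaev's two-term heat kernel asymptotics in every domain with compact C² boundary, and the optimal vanishing viscosity rate for the Lasry–Lions equation with arbitrary Lipschitz data.

## 1. Results

### 1.1 Setting

Let $\Omega\subset\mathbb R^n$ be bounded, open and connected, with $C^2$ boundary. Fix $d\in C^2_b(\mathbb R^n)$, positive in $\Omega$, negative outside $\overline\Omega$, and equal to the signed distance near $\partial\Omega$. Put $\nu=\nabla d$.

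The terminal cost $g$ is Lipschitz. The Lagrangian $f(s,x,v)$ satisfies:

**(H)** $f$ and $f_x$ are continuous and $f_v$ is $C^1$ on $[0,T]\times\mathbb R^n\times\mathbb R^n$. For some $\mu\ge1$,
$$\mu^{-1}I\le f_{vv}\le\mu I,\qquad |f_{vx}|+|f_{vs}|\le\mu(1+|v|),\qquad (|f|+|f_x|+|f_v|)(s,x,0)\le\mu .$$

These are essentially the hypotheses of [1]. For $H^1$ paths in $\overline\Omega$ set
$$J(\gamma)=\int_0^Tf(s,\gamma,\dot\gamma)\,ds+g(\gamma(T)),\qquad u(x)=\min_{\gamma(0)=x}J(\gamma).$$
Let $\mathcal M(x)$ be the set of minimizers from $x$, and let $\mathcal M=\bigcup_{x\in\overline\Omega}\mathcal M(x)$.

An **ε-control** consists of a filtered probability space, a Brownian motion $W$, an $\mathcal F_0$-measurable $X_0$, and a progressively measurable $\alpha$ with $E\int_0^T|\alpha|^2<\infty$, such that almost surely
$$X_s=X_0+\int_0^s\alpha+M_s\in\overline\Omega\quad\text{for all }s,\qquad M=\sqrt{2\varepsilon}\,W.$$
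Set
$$\mathcal J=\int_0^Tf(s,X,\alpha)\,ds+g(X_T),\qquad u^\varepsilon(x)=\inf_{X_0=x}E\mathcal J .$$
This is the control problem for $-\partial_tu-\varepsilon\Delta u+H(t,x,\nabla u)=0$ with state constraints, where $H(t,x,p)=\sup_v\{-p\cdot v-f(t,x,v)\}$.

Define
$$\theta=\nu\cdot f_{vv}^{-1}\nu,\qquad \Gamma=\nabla^2d\,v\cdot v+\nu\cdot f_{vv}^{-1}(f_x-f_{vs}-f_{vx}v).$$
Write $\theta_\gamma,\Gamma_\gamma,Q_\gamma$ for $\theta,\Gamma,f_{vv}$ evaluated at $(s,\gamma(s),\dot\gamma(s))$. The feedback multiplier of $\gamma\in\mathcal M$ is
$$\lambda_\gamma(s)=\Gamma_\gamma(s)^+/\theta_\gamma(s)\ \text{ if }\gamma(s)\in\partial\Omega,\qquad \lambda_\gamma(s)=0\ \text{ otherwise}.$$
Let $-\mathfrak a=-2.338\ldots$ be the first zero of the Airy function, and put
$$A(\gamma)=\mathfrak a\int_{\{s:\,\gamma(s)\in\partial\Omega\}}\Big(\frac{2\lambda_\gamma(s)^2}{\theta_\gamma(s)}\Big)^{1/3}ds .$$
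We show in Section 2 that $\mathcal M$ is compact and that $A$ is continuous on it.

### 1.2 The expansion

**Theorem 1.** For every $x\in\Omega$,
$$\boxed{\,u^\varepsilon(x)=u(x)+\varepsilon^{2/3}\min_{\gamma\in\mathcal M(x)}A(\gamma)+o(\varepsilon^{2/3}).\,}$$
Every limit law of processes that are optimal up to $o(\varepsilon^{2/3})$ is concentrated on the minimizers of $A$ in $\mathcal M(x)$. Moreover, uniformly in $x\in\Omega$,
$$-o(\varepsilon^{2/3})\le u^\varepsilon(x)-u(x)\le C\varepsilon^{2/3}+C\varepsilon|\log d(x)|.$$

This follows from a stronger statement of Γ-convergence type.

**Theorem 2.**

**(a)** Take ε-controls, along a sequence $\varepsilon\to0$, with $\limsup E[\mathcal J-u(X_0)]\le0$. Then the laws of $X$ are relatively compact. If they converge to $\pi$, then $\pi(\mathcal M)=1$ and
$$\liminf\varepsilon^{-2/3}E[\mathcal J-u(X_0)]\ge\int A\,d\pi .$$

**(b)** For each $\eta>0$ there are $C_\eta,\varepsilon_\eta>0$ with the following property. For $\varepsilon<\varepsilon_\eta$, $x\in\Omega$ and $\gamma\in\mathcal M(x)$, there is an ε-control from $x$, depending measurably on $\gamma$, which stays in $\Omega$ and satisfies
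$$\|X-\gamma\|_\infty\le C_\eta\varepsilon^{2/3},\qquad|X_T-\gamma(T)|\le C_\eta\varepsilon,$$
$$E\mathcal J\le u(x)+\varepsilon^{2/3}(A(\gamma)+\eta)+C_\eta\varepsilon|\log d(x)| .$$

### 1.3 Mean field games

Let $L$ satisfy (H). Let $F,G$ and their $x$-gradients be bounded and continuous on $\mathbb R^n\times\mathcal P(\overline\Omega)$. Fix $m_0\in\mathcal P(\overline\Omega)$ with $\int|\log d|\,dm_0<\infty$. A law $\pi$ on paths, with marginals $m_s$, generates the costs
$$f^\pi=L+F(x,m_s),\qquad g^\pi=G(x,m_T).$$

As in [1,2], $\pi$ is an **equilibrium** if it has initial marginal $m_0$ and is concentrated on minimizers for $(f^\pi,g^\pi)$. An **ε-equilibrium** is the law $\pi^\varepsilon$ of an ε-controlled process with $X_0\sim m_0$ that is optimal, among such processes, for the costs generated by $\pi^\varepsilon$.

The game is **monotone** if, for $\Phi=F$ and $\Phi=G$,
$$\langle m,m'\rangle_\Phi:=\int(\Phi(x,m)-\Phi(x,m'))\,d(m-m')\ge0,$$
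with equality only if $\Phi(\cdot,m)=\Phi(\cdot,m')$ on $\overline\Omega$. This is the condition of [1,2]. Under it all equilibria generate the same costs, and hence the same functional $A$. The equilibria themselves, and their marginals, need not be unique.

**Theorem 3.** For small ε, ε-equilibria exist. They are relatively compact as $\varepsilon\to0$, and every limit is an equilibrium. If the game is monotone, every limit $\pi$ **minimizes $\int A\,d\pi$ among all equilibria**, and along the convergent sequence
$$\mathfrak m_\varepsilon:=\int_0^T\langle m^\varepsilon_s,m_s\rangle_F\,ds+\langle m_T^\varepsilon,m_T\rangle_G=o(\varepsilon^{2/3}).$$

The game need not be potential. The selection is nontrivial even for absolutely continuous $m_0$, as the next example shows.

**Example.** Take $\Omega=(0,1)$, $T=3$, and on $\overline\Omega$ let
$$f=v^2/2+x,\qquad g(y)=y(y-\tfrac12)^2-(2y)^{3/2}/3.$$
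The least action from $x$ to $y$ is $((2x)^{3/2}+(2y)^{3/2})/3$. It is attained by descending along a parabola, resting at $0$, and rising along a parabola.

So *every* $x$ has exactly two minimizers. One stays at $0$ until time $3$, and the other leaves at time $2$. Here $\lambda=\theta=1$ at the boundary. Noise selects the path that leaves, and
$$u^\varepsilon(x)=u(x)+2^{1/3}\mathfrak a\,(2-\sqrt{2x})\,\varepsilon^{2/3}+o(\varepsilon^{2/3}).$$
Viewed as a game without interaction, this problem has a continuum of equilibria. Exactly one is a vanishing-noise limit.

### 1.4 Heat kernels and the Lasry–Lions equation

**Theorem 4.** Let $\Omega$ be a connected open set, possibly unbounded, with compact $C^2$ boundary. Let $p_\Omega$ be the Dirichlet kernel of $e^{t\Delta}$. For $x,y\in\Omega$ at intrinsic distance $\varrho$, as $t\to0$,
$$\log p_\Omega(t,x,y)=-\frac{\varrho^2}{4t}-\mathfrak a\Big(\frac{\varrho}{4t}\Big)^{1/3}\min_c\int_0^\varrho|c''|^{2/3}+o(t^{-1/3}).$$
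The minimum is over the unit-speed shortest paths $c$ from $x$ to $y$ in $\overline\Omega$.

For the last result $\Omega$ is bounded again. Let $1<p<\infty$ and let $F$ be Lipschitz on $\overline\Omega$. Let $v^\varepsilon\in C^2(\Omega)$ be the maximal (state-constraint) solution [4] of
$$v^\varepsilon+|\nabla v^\varepsilon|^p-\varepsilon\Delta v^\varepsilon=F,$$
and let $v$ be the state-constraint solution for $\varepsilon=0$.

**Theorem 5.** Put $\beta=\min\{\frac23,\frac p{2p-1}\}$. For small ε,
$$|v^\varepsilon-v|\le C\varepsilon^\beta\quad\text{on }\{d\ge\varepsilon\}.$$
The lower bound holds on all of $\Omega$, and so does the upper bound when $p>2$. For every $p$ there are data for which the exponent $\beta$ cannot be improved.

### 1.5 Previous results

**Rates.** Without a boundary, Chaintron–Daudin [7] and Cirant–Goffi [8] obtained the optimal rate $\varepsilon|\log\varepsilon|$ for uniformly convex Hamiltonians. The extension to boundary problems is raised in [7].

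With state constraints, Han–Tu [5] ($p\le2$) and Dutta–Nguyen–Tu [6] ($p>2$) proved the rate $\sqrt\varepsilon$. Their upper bounds require $F$ to equal its minimum on all of $\partial\Omega$. They obtain better one-sided bounds for more special data. An upper bound for general Lipschitz data is stated as open in [6]. Theorem 5 settles this with a sharp exponent, always larger than $1/2$. For uniformly convex problems, Theorem 1 also identifies the coefficient.

**Games.** The deterministic constrained theory is in [1–3]. Ergodic constrained games with fixed noise are treated in [9,10], and vanishing viscosity rates without constraints in [11,12]. I know of no earlier selection theorem under state constraints.

**Heat kernels.** The $t^{-1/3}$ term was predicted by Buslaev [13]. It was established outside smooth strictly convex obstacles by Ikeda–Kusuoka [14]. Hsu [15] obtained a finer expansion for the Neumann kernel between boundary points of such an obstacle joined by a unique shortest path. Theorem 4 allows any shape, any contact set and any set of shortest paths.

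**Method.** The one-dimensional Airy boundary layer is classical; see Ferrari–Spohn [16]. The difficulty here is the lower bound when minimizers are degenerate or branch along the boundary. We attach an approximate extremal to each sample path, by a penalization in the spirit of Ekeland's variational principle, and expand the cost around it. This extremal depends on the future of the noise. We show that the resulting anticipating stochastic integral is negligible at order $\varepsilon^{2/3}$.

## 2. Constrained extremals

We use three elementary properties of $C^2$ domains.

- **(G1)** Points $x,y\in\overline\Omega$ are joined in $\overline\Omega$ by a curve of length at most $C|x-y|$.
- **(G2)** Let $\mathcal K\subset\overline\Omega\times\mathbb R^n$ be compact, with $z\cdot\nu(y)>0$ whenever $(y,z)\in\mathcal K$ and $y\in\partial\Omega$. Then there is $\ell_0>0$ such that $y+\ell z\in\Omega$ for all $(y,z)\in\mathcal K$ and $0<\ell\le\ell_0$.
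- **(G3)** There is $r_0>0$ such that $y+r\nu(y)\in\overline\Omega$ whenever $\operatorname{dist}(y,\overline\Omega)\le r\le r_0$.

Let $0\le\delta\le1$. A **δ-extremal** is a minimizer of $\int_0^T[f(s,\gamma,\dot\gamma)+P(s,\gamma)]\,ds$ among paths in $\overline\Omega$ with given endpoints, where $P,P_x$ are continuous and $|P_x|\le\delta$. Write
$$q=f_v(s,\gamma,\dot\gamma),\qquad w=P_x(s,\gamma).$$
Elements of $\mathcal M$ are $0$-extremals. The next lemma is a fixed-endpoint version of [1, Theorem 3.1].

**Lemma 1.** The δ-extremals are bounded in $C^{1,1}$, uniformly in δ, $P$ and the endpoints. Almost everywhere,
$$\dot q=f_x+w-\lambda\nu(\gamma),\qquad 0\le\lambda=\mathbf 1_{\{\gamma\in\partial\Omega\}}\frac{\Gamma_\gamma+\nu\cdot Q_\gamma^{-1}w}{\theta_\gamma}\le C.\tag{1}$$

*Proof.* By (H),
$$|v|^2/C-C\le f\le C(1+|v|^2),\qquad |f_x|\le C(1+|v|^2),\qquad |f_v|\le C(1+|v|).$$
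With (G1) this gives $\int|\dot\gamma|^2\le C$. Let $y=d(\gamma)$ and $\mathcal C=\{s\in(0,T):y(s)=0\}$.

Let $\zeta\in H^1$ have compact support in $(0,T)$, with $\zeta\cdot\nu(\gamma)\ge0$ on $\mathcal C$. Take a cutoff $\chi\ge0$ equal to $1$ on its support, and $\kappa>0$. By (G2) and (G3), $\gamma+t(\zeta+\kappa\chi\nu(\gamma))$ is admissible for small $t>0$. Letting $t\to0$ and then $\kappa\to0$ gives
$$\int[(f_x+w)\cdot\zeta+q\cdot\dot\zeta]\ge0.$$

Apply this to nonnegative multiples of $\nu(\gamma)$, and to $\pm(\zeta-(\zeta\cdot\nu)\nu)$ for arbitrary $\zeta$. We obtain the first equation in (1) in distributions, with $\lambda$ a nonnegative Radon measure on $\mathcal C$. Thus $q$ is locally of bounded variation, and $\gamma$ has locally bounded one-sided derivatives.

For $a\le b$ in $\mathcal C$, within a fixed compact subinterval of $(0,T)$,
$$q(b+)-q(a-)=-\lambda([a,b])\,\nu(\gamma(a))+O(b-a).$$
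The inverse of $v\mapsto f_v$ is $C^1$ in all variables, with derivative in $q$ at least $\mu^{-1}I$. Hence
$$\dot y(b+)-\dot y(a-)\le-\mu^{-1}\lambda([a,b])+O(b-a).$$
The left side is nonnegative, because $y\ge0$ vanishes at $a$ and $b$. So $\lambda$ has a locally bounded density, and $\gamma$ is locally $C^{1,1}$. Differentiating,
$$\ddot y=\Gamma_\gamma+\nu\cdot Q_\gamma^{-1}w-\theta_\gamma\lambda .\tag{2}$$
Since $\dot y=\ddot y=0$ a.e. on $\mathcal C$, the formula for $\lambda$ follows.

For the uniform bound, put $f^0=f-f(s,x,0)$. This function is $C^1$, with $|f^0_s|\le C(1+|v|^2)$. The energy $q\cdot\dot\gamma-f^0$ lies between $|\dot\gamma|^2/(2\mu)$ and $\mu|\dot\gamma|^2/2$. Its derivative is $(f_x(s,\gamma,0)+w)\cdot\dot\gamma-f^0_s$, which is uniformly bounded in $L^1$. So $\dot\gamma$ is uniformly bounded, and then so are $\lambda$ and $\ddot\gamma$. ∎

**Moving endpoints.** If the endpoints of an extremal are moved within $\overline\Omega$ by a small distance $r$, the new endpoints are joined by a path that is $Cr$-close to it and whose cost $J$ differs by at most $Cr$. To see this, use (G1) during $[0,r]$ and $[T-r,T]$, and reparametrize the extremal affinely in between.

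Consequently $u$ is Lipschitz and $\mathcal M$ is compact in $C^1$.

For $\gamma\in\mathcal M$, let $O_\gamma$ be the interior of $\{s\in(0,T):\gamma(s)\in\partial\Omega,\ \Gamma_\gamma(s)>0\}$.

**Lemma 2.** We have $\lambda_\gamma=0$ a.e. outside $O_\gamma$. Suppose that $\gamma_k$ are $\delta_k$-extremals, $\delta_k\to0$, and $\gamma_k\to\gamma\in\mathcal M$ uniformly. Then:

1. $\gamma_k\to\gamma$ in $C^1$.
2. On each compact subset of $O_\gamma$, $\gamma_k$ eventually lies in $\partial\Omega$ and $\lambda_k\to\lambda_\gamma$ uniformly.
3. $\lambda_k\to\lambda_\gamma$ and $\dot q_k\to\dot q$ in $L^2$.

In particular, $A$ is continuous on $\mathcal M$.

*Proof.* By (2), $y=d(\gamma)$ is convex on each component of $\{\Gamma_\gamma>0\}$. Its zero set in that component is therefore an interval, possibly empty or a point. This proves the first assertion. Item 1 follows from Lemma 1.

Let $[s-r,s+r]$ lie in a fixed compact subset of $O_\gamma$. There, for large $k$, $\ddot y_k\ge c>0$ wherever $y_k>0$. If $y_k(s)>0$, move from $s$ in a direction in which its derivative is nonnegative. Then $y_k$ stays positive and reaches $cr^2/2$. This is impossible for large $k$, since $y_k\to0$ uniformly there. With (1), this proves item 2.

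At almost every $s\notin O_\gamma$, either $y(s)>0$ or $\Gamma_\gamma(s)\le0$. In both cases $\lambda_k(s)\to0$ by (1). Dominated convergence gives item 3. ∎

We now compare one sample path of an ε-control with an extremal $\gamma$ satisfying $\gamma(0)=X_0$. Put
$$Z=X-\gamma,\qquad\xi=\alpha-\dot\gamma,\qquad D(\xi)=f(s,\gamma,\dot\gamma+\xi)-f(s,\gamma,\dot\gamma)-q\cdot\xi .$$
Then $|\xi|^2/(2\mu)\le D(\xi)\le\mu|\xi|^2/2$, and $D(\xi)=\frac12Q_\gamma\xi\cdot\xi+o(|\xi|^2)$ uniformly as $\xi\to0$. We define pathwise
$$\int q\cdot dM:=q(T)\cdot M_T-\int_0^T\dot q\cdot M\,ds.$$

**Lemma 3.** There is a modulus of continuity $\sigma$, depending only on the data, such that
$$\mathcal J-J(\gamma)=\int_0^T[\lambda\nu(\gamma)\cdot Z-w\cdot Z+D(\xi)]\,ds-\int q\cdot dM+\mathcal R,\tag{3}$$
$$|\mathcal R|\le C|Z_T|+\sigma(\|Z\|_\infty)\int_0^T(|Z|+D(\xi))\,ds.$$

*Proof.* By (H) and the uniform continuity of $f_x$ on compact sets,
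$$|f(s,X,\alpha)-f(s,\gamma,\alpha)-f_x(s,\gamma,\dot\gamma)\cdot Z|\le\sigma_0(|Z|)|Z|+C|Z|(|\xi|+|\xi|^2)$$
for some modulus $\sigma_0$. Also $|Z||\xi|\le|Z|^{1/2}(|Z|+|\xi|^2)$. Finally, $dZ=\xi\,ds+dM$ gives
$$\int q\cdot\xi\,ds=q(T)\cdot Z_T-\int\dot q\cdot Z\,ds-\int q\cdot dM.$$
Now use (1) and the Lipschitz bound on $g$. ∎

## 3. Proof of Theorem 2(a)

**Lemma 4.** Given $\lambda,\theta>0$ and $0<\eta<1$, there is $\psi\in C^2([0,\infty))$, constant for large $y$, such that
$$\lambda y+\psi''-\tfrac\theta2\psi'^2\ge(\mathfrak a-2\eta)(2\lambda^2/\theta)^{1/3}\qquad(y\ge0).$$

*Proof.* Let $b_0(y)=-(\mathrm{Ai}'/\mathrm{Ai})(y-\mathfrak a+\eta)$. It is smooth on $[0,\infty)$, grows like $\sqrt y$, and satisfies $y+b_0'-b_0^2=\mathfrak a-\eta$.

Take a cutoff $\chi$ equal to $1$ on $[0,R]$ and $0$ beyond $2R$, with $|\chi'|\le2/R$. For $b=\chi b_0$,
$$y+b'-b^2=\chi(\mathfrak a-\eta)+(1-\chi)y+\chi(1-\chi)b_0^2+\chi'b_0\ge\mathfrak a-2\eta$$
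if $R$ is large. Set $\psi'(y)=(2k/\theta)\,b(ky)$ with $k^3=\theta\lambda/2$. ∎

Write $\mathcal E=\mathcal J-u(X_0)$ and $\rho=\|M\|_\infty$, so that $E\rho^2\le C\varepsilon$. Below, $C$ is independent of ε and η. The $o(\cdot)$ terms are deterministic and refer to $\varepsilon\to0$ with η fixed.

### Step 1. A good event

Coercivity gives $\mathcal E\ge C^{-1}\int|\alpha|^2-C$. Suppose $\mathcal E\le1$ and $\rho\le r_0$. Put $Y=X-M$ and $\hat Y=Y+\rho\nu(Y)$. By (G3), $\hat Y$ is an $H^1$ path in $\overline\Omega$. It is $C\rho$-close to $X$, and its derivative differs from $\alpha$ by at most $C\rho|\alpha|$. Hence
$$0\le J(\hat Y)-u(\hat Y_0)\le\mathcal E+C\rho .\tag{4}$$

Since $\mathcal E\ge-C$, we get $\mathcal E\ge-C\rho$ in all cases. Therefore $E|\mathcal E|\le E\mathcal E+C\sqrt\varepsilon$, and so $E|\mathcal E|\to0$.

By the direct method, paths with $J(\gamma)-u(\gamma(0))\to0$ approach $\mathcal M$ uniformly. So (4) shows that $\operatorname{dist}(X,\mathcal M)\to0$ in probability. This proves relative compactness and $\pi(\mathcal M)=1$.

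For the inequality we may assume $E\mathcal E\le C\varepsilon^{2/3}$, since $A$ is bounded. Let
$$\mathcal G=\{\mathcal E\le\varepsilon^{1/8},\ \rho\le\varepsilon^{1/8}\}.$$
Then
$$\mathbb P(\mathcal G^c)\le C\varepsilon^{3/8},\qquad E[\mathcal E\mathbf 1_{\mathcal G^c}]\ge-C\,\mathbb P(\rho>\varepsilon^{1/8})\ge-C\varepsilon^{3/4}.\tag{5}$$
On $\mathcal G$ we have $\operatorname{dist}(X,\mathcal M)\le o(1)$.

### Step 2. Finitely many models

Fix a small $\eta>0$. Extend $A$ to a bounded continuous function on path space.

For each $\gamma_*\in\mathcal M$, choose finitely many disjoint compact intervals $I\subset O_{\gamma_*}$, and constants $0<\lambda_I<\min_I\lambda_{\gamma_*}$ and $\theta_I>\max_I\theta_{\gamma_*}$, such that
$$\sum_I|I|\,\mathfrak a\,(2\lambda_I^2/\theta_I)^{1/3}\ge A(\gamma_*)-\eta.\tag{6}$$

By Lemma 2 there is $r\in(0,1]$ such that every $r$-extremal $\gamma$ with $\|\gamma-\gamma_*\|_\infty\le r$ satisfies
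$$\gamma\in\partial\Omega,\quad\lambda\ge\lambda_I,\quad\theta_\gamma\le\theta_I\quad\text{on each }I,\qquad\|\dot q-\dot q_*\|_{L^2}\le\eta .\tag{7}$$
Decrease $r$ so that $|A-A(\gamma_*)|\le\eta$ on the ball of radius $r$ about $\gamma_*$.

Cover $\mathcal M$ by finitely many balls with centers $\gamma_i$ and radii $r_i/2$. Set $\delta=\min r_i$.

### Step 3. An extremal for each sample path

Fix an outcome in $\mathcal G$. Let $\gamma$ be a δ-extremal from $X_0$ to $X_T$ for
$$P(s,z)=\delta\sqrt{\varepsilon^2+|z-X_s|^2}.$$
We eliminate $\gamma$ before taking expectations, so its measurability is irrelevant.

Some $\gamma_*\in\mathcal M$ is $o(1)$-close to $X$. Moving its endpoints gives a competitor, so
$$J(\gamma)+\delta\int|Z|\le u(X_0)+o(1).$$
Since $J(\gamma)\ge u(X_0)$, we get $\int|Z|\le o(1)$. Both $\gamma$ and $\gamma_*$ are uniformly Lipschitz, so $\|Z\|_\infty\le o(1)$. Thus, for small ε, there is an index $i$ such that both $X$ and $\gamma$ are within $r_i$ of $\gamma_i$, and (7) holds for this center.

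In (3) we have $Z_T=0$ and $-w\cdot Z\ge\delta|Z|-\varepsilon$. Also $\lambda\nu(\gamma)\cdot Z\ge\lambda d(X)-C|Z|^2$, since $\lambda d(\gamma)=0$. Hence
$$\mathcal E\ge(1-o(1))S-T\varepsilon-\int q\cdot dM,\qquad S:=\int_0^T[\lambda d(X)+\delta|Z|+D(\xi)]\,ds .\tag{8}$$
All three terms of $S$ are nonnegative.

### Step 4. The anticipating integral

Extend $M$ and the filtration constantly after $T$. Define
$$h(s)=\min\{s+\varepsilon,\ \varepsilon^{1/3}/\eta\},\qquad \bar M_s=\frac1{h(s)}\int_s^{s+h(s)}M,\qquad U=\bar M-M .$$
The derivative of $\bar M$ is
$$N_s=\frac{(1+h')(M_{s+h}-M_s)-h'U_s}{h}.$$
Both $U_s$ and $N_s$ are $\mathcal F_{s+h(s)}$-measurable and have conditional mean zero given $\mathcal F_s$. Moreover,
$$E|U_s|^2\le C\varepsilon h(s),\qquad E|N_s|^2\le C\varepsilon/h(s).\tag{9}$$
Since $\bar M_T=M_T$, integration by parts gives
$$\int q\cdot dM=\int_0^Tq\cdot N\,ds+q(0)\cdot U_0+\int_0^T\dot q\cdot U\,ds .$$

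Let $a_s$ be the projection of $f_v(s,X_s,\alpha_s)$ onto a fixed closed ball containing the momenta $q$ of all extremals. The process $a$ is bounded and **adapted**, and $|q-a|\le C(|\xi|+|Z|)$. So $\|q-a\|_{L^2}^2\le CS$ once $\|Z\|_\infty\le\delta$.

Write $q=a+(q-a)$ in the first integral and $\dot q=\dot q_i+(\dot q-\dot q_i)$ in the last. Young's inequality and (7) give
$$\int q\cdot dM\le\int_0^Ta\cdot N\,ds+C\sqrt\eta\,S+R_1,\tag{10}$$
where
$$R_1=\eta^{-1/2}\|N\|_{L^2}^2+C|U_0|+\eta\|U\|_{L^2}+\sum_j\Big|\int_0^T\dot q_j\cdot U\,ds\Big|.$$
The sum runs over the finitely many deterministic centers $\gamma_j$.

The variables $U_s$ and $U_{s'}$ are uncorrelated for $s'\ge s+h(s)$. So each term of the sum has second moment at most $C\varepsilon\max h^2=C\eta^{-2}\varepsilon^{5/3}$. By (9),
$$E\|N\|_{L^2}^2\le C\eta\varepsilon^{2/3}+C\varepsilon|\log\varepsilon|,\qquad E|U_0|\le C\varepsilon,\qquad E\|U\|_{L^2}\le C\eta^{-1/2}\varepsilon^{2/3}.$$
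Therefore
$$ER_1\le C\sqrt\eta\,\varepsilon^{2/3}+o(\varepsilon^{2/3}).\tag{11}$$

The variables $a_s\cdot N_s$ have mean zero and the same orthogonality property. So $E(\int a\cdot N)^2\le C\varepsilon$, and by (5),
$$\Big|E\Big[\mathbf 1_{\mathcal G}\int a\cdot N\Big]\Big|=\Big|E\Big[\mathbf 1_{\mathcal G^c}\int a\cdot N\Big]\Big|\le C\varepsilon^{11/16}=o(\varepsilon^{2/3}).\tag{12}$$

### Step 5. The boundary layer

Let $I$ be one of the finitely many intervals attached to the centers. Take $\psi$ from Lemma 4 for $(\lambda_I,\theta_I,\eta)$, and put $y_s=\varepsilon^{-2/3}d(X_s)$. For small ε, $|\nu(X_s)|=1$ wherever $\psi''(y_s)\ne0$. Itô's formula for $\varepsilon\psi(y_s)$ gives
$$-\varepsilon^{1/3}\int_I\psi'(y)\,\nu(X)\cdot\alpha\,ds=\varepsilon^{2/3}\int_I\psi''(y)\,ds+R_I,\tag{13}$$
where
$$R_I=\varepsilon^{1/3}\int_I\psi'\,\nu(X)\cdot dM+\varepsilon^{4/3}\int_I\psi'\,\Delta d(X)\,ds-\varepsilon[\psi(y)]_{\partial I}.$$
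Thus $E|R_I|\le C_\eta\varepsilon^{5/6}$.

Return to the outcome of Step 3, and let $I$ be attached to its center $\gamma_i$. Uniformly as $z\to0$,
$$\sup_\xi\,(z\cdot\xi-D(\xi))=\tfrac12Q_\gamma^{-1}z\cdot z+o(|z|^2).$$
Taking $z=-\varepsilon^{1/3}\psi'(y)\nu(X)$ and using (7), we get on $I$
$$D(\xi)\ge-\varepsilon^{1/3}\psi'\,\nu(X)\cdot(\alpha-\dot\gamma)-\tfrac{\theta_I}2\varepsilon^{2/3}\psi'^2-o(\varepsilon^{2/3}).$$

On $I$ the extremal lies in $\partial\Omega$, so $\nu(\gamma)\cdot\dot\gamma=0$. Hence
$$\varepsilon^{1/3}|\psi'\,\nu(X)\cdot\dot\gamma|\le C_\eta\varepsilon^{1/3}|Z|\le\delta|Z|.$$
With (13) this yields
$$\int_I[\lambda d(X)+\delta|Z|+D]\,ds\ge\varepsilon^{2/3}\int_I\Big[\lambda_Iy+\psi''-\tfrac{\theta_I}2\psi'^2\Big]ds-|R_I|-o(\varepsilon^{2/3}).$$

Sum over $I$, and use Lemma 4, (6) and $|A(X)-A(\gamma_i)|\le\eta$. With $R_2=\sum|R_I|$, summed over the intervals of all centers,
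$$S\ge\varepsilon^{2/3}(A(X)-C\eta-o(1))-R_2,\qquad ER_2=o(\varepsilon^{2/3}).\tag{14}$$

### Step 6. Conclusion

By (8), (10) and (14), on $\mathcal G$ we have
$$\mathcal E\ge\varepsilon^{2/3}\big(A(X)-C\sqrt\eta-o(1)\big)-\int a\cdot N-R_1-R_2 .$$
The extremal $\gamma$ no longer appears. Taking expectations and using (5), (11) and (12),
$$\varepsilon^{-2/3}E\mathcal E\ge EA(X)-C\sqrt\eta-o(1).$$
Let $\varepsilon\to0$ and then $\eta\to0$. ∎

## 4. Proof of Theorem 2(b)

### Step 1. Profiles

A **profile** is a pair $(\varphi,B)$, where $\varphi\in C_c^\infty(\mathbb R^n)$, $\int\varphi^2=1$, and $B$ is a matrix with $B+B^{\mathsf T}=2I$. Set $b=2B\nabla\varphi/\varphi$ where $\varphi\neq0$, and $b=0$ elsewhere. Then
$$\operatorname{div}(b\varphi^2)=\Delta\varphi^2,\qquad\int|b|^2\varphi^2<\infty .$$

The superposition principle [17, Theorem 2.5] states that a narrowly continuous probability solution of a Fokker–Planck equation, whose coefficients are integrable against it, is the flow of marginals of a solution of the martingale problem. Concatenating unit time intervals, we obtain a weak solution of
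$$d\Xi=b(\Xi)\,d\tau+\sqrt2\,d\tilde W,\qquad \tau\ge0,$$
with law $\varphi^2dz$ at every time. By continuity it never leaves $\operatorname{supp}\varphi$.

A profile **fits** $(s,\gamma)\in[0,T]\times\mathcal M$ if either $\gamma(s)\in\Omega$, or $z\cdot\nu(\gamma(s))>0$ on $\operatorname{supp}\varphi$. Its **price** is
$$\int\big[2\,Q_\gamma(s)B\nabla\varphi\cdot B\nabla\varphi+\lambda_\gamma(s)\,(z\cdot\nu(\gamma(s)))\,\varphi^2\big]\,dz .$$

Write $A(\gamma)=\int_0^Te_\gamma$, where $e_\gamma=\mathfrak a(2\lambda_\gamma^2/\theta_\gamma)^{1/3}$ at contact times and $e_\gamma=0$ otherwise. We claim that the infimum of the price over fitting profiles is at most $e_\gamma(s)$.

If $\gamma(s)\in\Omega$, spread out $\varphi$ by dilation. If $\gamma(s)\in\partial\Omega$, the vector $t=Q^{-1}\nu/\theta-\nu$ is orthogonal to $\nu$. Take
$$B=I+t\otimes\nu-\nu\otimes t,\qquad\text{so that}\qquad QB\nu\cdot B\nu=1/\theta .$$
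Let $\varphi$ be the product of $\varphi_1(z\cdot\nu)$, with $\varphi_1\in C_c^\infty(0,\infty)$ normalized in $L^2$, and an increasingly spread out function of the tangential variables. The price tends to
$$\int_0^\infty\Big(\frac2\theta\varphi_1'^2+\lambda y\varphi_1^2\Big)dy.$$
The infimum over $\varphi_1$ is the bottom of the Dirichlet spectrum of $-\frac2\theta\partial_y^2+\lambda y$ on the half-line. This equals $\mathfrak a(2\lambda^2/\theta)^{1/3}$, which proves the claim.

### Step 2. Finitely many profiles

The functions $\lambda_\gamma(s)$ and $e_\gamma(s)$ are upper semicontinuous in $(s,\gamma)$. Given $\gamma_*\in\mathcal M$, choose a continuous $\bar e>e_{\gamma_*}$ with $\int\bar e<A(\gamma_*)+\eta$. For a fixed profile, the set of $(s,\gamma)$ that it fits with price below $\bar e(s)$ is open.

By compactness there are a partition $0=s_0<\dots<s_m=T$, profiles $(\varphi_j,B_j)$, and a closed neighborhood $\mathcal N$ of $\gamma_*$ in $\mathcal M$, such that the $j$-th profile fits with price below $\bar e$ on $[s_{j-1},s_j]\times\mathcal N$. Shrinking $\mathcal N$, we have $\int\bar e\le A(\gamma)+2\eta$ for $\gamma\in\mathcal N$.

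Finitely many such neighborhoods cover $\mathcal M$. Assign each $\gamma$ to the first one containing it. Let $K\ge1$ bound $|z|$ on all the supports.

### Step 3. The process

Let $r=c\min\{\varepsilon,d(x)\}$, with $c=c(\eta)\in(0,1)$ small. Define
$$\ell(s)=\min\Big\{\sqrt{r^2+\varepsilon s},\ \varepsilon^{2/3},\ \sqrt{\varepsilon^2+\varepsilon(T-s)}\Big\}.$$

On $[s_{j-1},s_j)$, run the diffusion of the $j$-th profile with the clock $d\tau=\varepsilon\ell^{-2}ds$; run the last one up to $T$. Take these diffusions independent, with $\mathcal F_0$-measurable initial values. The resulting process $\Xi_s$ satisfies
$$\ell\,d\Xi=(\varepsilon/\ell)\,b_j(\Xi)\,ds+\sqrt{2\varepsilon}\,dW$$
between the $s_j$, for a Brownian motion $W$. At $s_j$, $0<j<m$, it has a jump $\zeta_j$ with $|\zeta_j|\le2K$.

We remove the jumps by a shift, and lift the process inward while doing so. Let $h=\varepsilon^{1/3}$. Let $\kappa(s)$ be continuous and piecewise affine, equal to $4K$ on each $[s_j,s_j+h]$ and zero outside the intervals $[s_j-h,s_j+2h]$, $0<j<m$. Set
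$$V_s=\Xi_s+\kappa(s)\nu(\gamma(s))-\sum_{0<j<m}\zeta_j\Big(1-\frac{s-s_j}h\Big)_+\mathbf 1_{s\ge s_j},$$
$$X_s=\gamma(s)+\ell(s)V_s-rV_0\Big(1-\frac{\varepsilon s}{r^2}\Big)_+ .\tag{15}$$
Then $X$ is continuous, starts at $x$, and has martingale part $\sqrt{2\varepsilon}\,W$. It depends measurably on $\gamma$ and satisfies the two distance bounds in (b).

We check the constraint. At a contact time, $V_s\cdot\nu\ge K$ if a shift is active, and $V_s\cdot\nu\ge\Xi_s\cdot\nu>0$ otherwise. By Step 2, the pairs $(\gamma(s),V_s)$ therefore lie in a fixed compact set to which (G2) applies. So $X_s\in\Omega$ for $s\ge r^2/\varepsilon$ and small ε. For $s\le r^2/\varepsilon\le r$ we have $|X_s-x|\le C_\eta r$, with $C_\eta$ independent of $c$. So $X_s\in\Omega$ if $c$ is small.

### Step 4. The cost

Differentiating (15) gives $\xi=\varepsilon^{1/3}b_j(\Xi)+\hat\xi$, with
$$|\hat\xi|\le C_\eta\Big[\frac\varepsilon\ell(1+|b_j(\Xi)|)\mathbf 1_{\ell<\varepsilon^{2/3}}+\varepsilon^{1/3}\mathbf 1_{\kappa>0}\Big].$$
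The last term of (15) is covered by this bound, because $\ell\le\sqrt2\,r$ while it is active. Integrating,
$$E\int_0^T|\hat\xi|^2\le C_\eta\varepsilon|\log r|.$$

Next, $D(\xi)\le(1+\eta)D(\varepsilon^{1/3}b_j(\Xi))+C_\eta|\hat\xi|^2$. By dominated convergence, uniformly in $s$ and $\gamma$,
$$\varepsilon^{-2/3}E\,D(\varepsilon^{1/3}b_j(\Xi_s))\to2\int Q_\gamma(s)B_j\nabla\varphi_j\cdot B_j\nabla\varphi_j\,dz .$$

Finally, $Z=\varepsilon^{2/3}\Xi$ outside a set of times of measure at most $C_\eta\varepsilon^{1/3}$. Take expectations in (3), where now $w=0$ and $q$ is deterministic. The leading terms add up to the price, so
$$E\mathcal J-u(x)\le(1+\eta)\,\varepsilon^{2/3}\int_0^T\bar e+o(\varepsilon^{2/3})+C_\eta\varepsilon|\log r|,$$
uniformly in $\gamma$. Since $|\log r|\le C_\eta(|\log\varepsilon|+|\log d(x)|)$, this proves (b) after renaming η. ∎

**Proof of Theorem 1.** Part (b) gives both upper bounds. Part (a), applied to controls that are optimal up to $o(\varepsilon^{2/3})$, gives the matching lower bound and the selection. Applying (a) along arbitrary initial points $x_\varepsilon$, and using $A\ge0$, gives the uniform lower bound. ∎

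## 5. Proofs of Theorems 3 and 4

### Proof of Theorem 3

*Existence.* Apply Theorem 2(b) with $f=|v|^2$, $g=0$, and constant paths distributed according to $m_0$. This gives an ε-control with $X_0\sim m_0$ and $E\int|\alpha|^2\le C$. By coercivity there is $K$, independent of ε and of the coupling, such that any control with energy above $K$ is worse than this one.

Let $\mathcal K$ be the set of laws of $(X,Y)$, with $Y=\int_0^\cdot\alpha$, over ε-controls with $X_0\sim m_0$ and $E\int|\dot Y|^2\le K$. It is convex and tight. It is closed, because the energy is lower semicontinuous, and the requirement that $(X-X_0-Y)/\sqrt{2\varepsilon}$ be a Brownian motion in the canonical filtration passes to weak limits.

The functional $E\int L(s,X,\dot Y)$ is affine on $\mathcal K$, and lower semicontinuous by Tonelli's theorem. The coupling cost is affine in the player's law, and jointly continuous in the laws of the player and of the population. So the best-response map has nonempty convex values and closed graph. The Kakutani–Fan–Glicksberg theorem gives an ε-equilibrium.

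*Convergence.* The energy bound gives tightness as $\varepsilon\to0$. Suppose $\pi^\varepsilon\to\pi$, with processes $X^\varepsilon$. Let $\mathcal J,u,A$ refer to $(f^\pi,g^\pi)$, which satisfy our hypotheses. The cost generated by $\pi^\varepsilon$ is $\mathcal J+\Phi^\varepsilon(X)$, where
$$\Phi^\varepsilon(X)=\int_0^T[F(X_s,m^\varepsilon_s)-F(X_s,m_s)]\,ds+G(X_T,m_T^\varepsilon)-G(X_T,m_T).$$
Both the supremum norm and the Lipschitz constant of $\Phi^\varepsilon$ tend to zero.

By optimality and Theorem 2(b), applied to a measurable selection of minimizers, $E\mathcal J(X^\varepsilon)\le\int u\,dm_0+o(1)$. By Theorem 2(a), $\pi$ is an equilibrium.

*Selection.* Let $\tilde\pi$ be any equilibrium, with marginals $\tilde m_s$. Adding the optimality inequalities of $\pi$ and $\tilde\pi$ gives
$$\int_0^T\langle m_s,\tilde m_s\rangle_F\,ds+\langle m_T,\tilde m_T\rangle_G\le0.$$
So they generate the same costs on $\overline\Omega$, as in [2]. Monotonicity then gives
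$$\tilde{\mathfrak m}_\varepsilon:=\int\Phi^\varepsilon\,d(\pi^\varepsilon-\tilde\pi)\ge0 .$$

Let $\tilde X^\varepsilon$ be the process of Theorem 2(b) with $\gamma\sim\tilde\pi$. It stays within $C_\eta\varepsilon^{2/3}$ of $\gamma$, and $\operatorname{Lip}\Phi^\varepsilon\to0$. Hence
$$E\Phi^\varepsilon(\tilde X^\varepsilon)=\int\Phi^\varepsilon d\tilde\pi+o(\varepsilon^{2/3}).$$
Optimality of $X^\varepsilon$ against $\tilde X^\varepsilon$ now gives
$$E\mathcal J(X^\varepsilon)-\int u\,dm_0+\tilde{\mathfrak m}_\varepsilon\le\varepsilon^{2/3}\Big(\int A\,d\tilde\pi+\eta+o(1)\Big).$$
Apply Theorem 2(a) and let $\eta\to0$:
$$\int A\,d\pi+\limsup\varepsilon^{-2/3}\tilde{\mathfrak m}_\varepsilon\le\int A\,d\tilde\pi .$$
This proves the selection. The choice $\tilde\pi=\pi$ gives $\mathfrak m_\varepsilon=o(\varepsilon^{2/3})$. ∎

### Proof of Theorem 4

If $\Omega$ is unbounded, the strong Markov property gives $0\le p_\Omega-p_{\Omega\cap B_R}\le e^{-R^2/(5t)}$ at $(t,x,y)$, for large $R$ and small $t$. So we may assume that $\Omega$ is bounded.

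Take $T=1$, $f=|v|^2/4$ and $g(z)=K|z-y|$. By (G1), for large $K$ the set $\mathcal M(x)$ consists of the constant-speed shortest paths to $y$. Here $u(x)=\varrho^2/4$, $\theta=2$ and $\lambda=|\ddot\gamma|/2$. Hence
$$A_*:=\min_{\mathcal M(x)}A=\mathfrak a\,(\varrho/4)^{1/3}\min_c\int_0^\varrho|c''|^{2/3}.$$

Let $\mathbb W$ be the law of $x+\sqrt{2\varepsilon}\,W$. We use Föllmer's entropy representation (see [18]). A process from $x$ with drift $\alpha$ has relative entropy at most $E\int|\alpha|^2/(4\varepsilon)$ with respect to $\mathbb W$. Conversely, every law of finite relative entropy is realized by a drift for which equality holds.

*Upper bound.* Apply the second statement to the law proportional to $e^{-g(X_1)/\varepsilon}\mathbf 1_{\{X\subset\Omega\}}\mathbb W$. It gives
$$\int p_\Omega(\varepsilon,x,z)e^{-g(z)/\varepsilon}dz\le e^{-u^\varepsilon(x)/\varepsilon}.$$
The Gaussian bound gives $p_\Omega(\varepsilon^2,z,y)\le C\varepsilon^{-n}e^{-g(z)/\varepsilon}$. So
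$$p_\Omega(\varepsilon+\varepsilon^2,x,y)\le C\varepsilon^{-n}e^{-u^\varepsilon(x)/\varepsilon}.$$

*Lower bound.* Take the process of Theorem 2(b) for a path with $A=A_*$. It stays in $\Omega$ and ends in $B(y,C_\eta\varepsilon)$. A law concentrated on an event has relative entropy at least $-\log$ of the $\mathbb W$-probability of that event. Since $g\ge0$,
$$-\varepsilon\log\int_{B(y,C_\eta\varepsilon)}p_\Omega(\varepsilon,x,z)\,dz\le\varrho^2/4+\varepsilon^{2/3}(A_*+\eta)+O(\varepsilon).$$
On this ball $p_\Omega(\varepsilon^2,z,y)\ge c_\eta\varepsilon^{-n}$, by comparison with the kernel of $B(y,2C_\eta\varepsilon)$ and scaling.

Put $t=\varepsilon+\varepsilon^2$, so that $1/\varepsilon=1/t+O(1)$. The semigroup property and Theorem 1 give the result on letting $\eta\to0$. ∎

## 6. Proof of Theorem 5

Let $k=p/(p-1)$ and $j=\min\{2,k\}$. Then $\beta=j/(j+1)$, so $j(1-\beta)=\beta$. Let $L(a)=c_p|a|^k$ be the Legendre transform of $|\cdot|^p$. Adding a constant, we assume $F\ge0$.

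Lasry and Lions [4, Section VII] proved that $v^\varepsilon(x)$ is the infimum of
$$\mathcal V=E\int_0^\infty e^{-s}[L(\alpha)+F(X)]\,ds$$
over feedback controls that keep $X$ in $\Omega$. The function $v$ is the corresponding deterministic value [19], and it is Lipschitz by (G1). We use the elementary inequality
$$L(a+\xi)\le L(a)+\nabla L(a)\cdot\xi+C(1+L(a))(|\xi|^j+|\xi|^k).\tag{16}$$

**Upper bound.** Let $\gamma$ be optimal for $v(x)$. Dynamic programming gives $L(\dot\gamma)\le C+C|\dot\gamma|$, so $|\dot\gamma|\le C$.

Take the profile with $B=I$ and $\varphi$ proportional to $\exp(-1/(1-|z|^2))$ on the unit ball. Then $b(\Xi)$ has mean zero and all moments. Define $X$ by (15), with the same clock, and with
$$V=\Xi+2\nu(\gamma),\qquad\ell=\min\{\sqrt{r^2+\varepsilon s},\ \varepsilon^\beta\},\qquad r=c\min\{\varepsilon,d(x)\}.$$
As in Section 4, $X$ stays in a compact subset of $\Omega$. Itô's formula and the equation then give $v^\varepsilon(x)\le\mathcal V$.

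For $\xi=\alpha-\dot\gamma$ we have
$$\int_0^\infty e^{-s}|E\xi|\,ds\le C\varepsilon^\beta,\qquad E|\xi|^m\le C\big((\varepsilon/\ell)^m+\ell^m\big)\quad(m=j,k).$$
By (16), the times with $\ell=\varepsilon^\beta$ contribute at most $C\varepsilon^\beta$ to $\mathcal V-v(x)$.

It remains to integrate $(\varepsilon/\ell)^j+(\varepsilon/\ell)^k$ over the initial layer, whose length is at most $h:=\varepsilon^{2\beta-1}\le1$.

- If $k\ge2$ and $d(x)\ge\varepsilon$, then $\varepsilon/\ell\le C$, and the integral is at most $C\varepsilon|\log\varepsilon|$.
- If $k<2$, it is at most $2\int_0^h(\varepsilon/s)^{k/2}ds\le C\varepsilon^\beta$ for every $x\in\Omega$.

This proves the upper bound.

**Lower bound.** Consider any admissible control from $x$. We may assume $\mathcal V\le\max v$. With the constant window $h=\varepsilon^{2\beta-1}$, put
$$U_s=\frac1h\int_s^{s+h}(M_t-M_s)\,dt,\qquad N_s=\frac{M_{s+h}-M_s}h .$$
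The pair $(U_s,N_s)$ is centered Gaussian and independent of $\mathcal F_s$. Its components have sizes $\varepsilon^\beta$ and $\varepsilon^{1-\beta}$. The path $X+U$ is absolutely continuous, with derivative $\alpha+N$.

Let $T_\varepsilon=|\log\varepsilon|$. By Doob's inequality, outside an event of probability $C\varepsilon|\log\varepsilon|$, the path $X+U$ stays on $[0,T_\varepsilon]$ in a small neighborhood of $\overline\Omega$ where the nearest-point projection is defined. Projection multiplies its speed by at most $1+C|U|$. Using the projected path in the deterministic problem gives
$$v(x)\le C|U_0|+\int_0^{T_\varepsilon}e^{-s}\big[(1+C|U|)L(\alpha+N)+F(X)+C|U|\big]ds+C\varepsilon .$$
The right side is nonnegative on the exceptional event as well. By (16),
$$E\big[(1+C|U_s|)L(\alpha_s+N_s)\mid\mathcal F_s\big]\le L(\alpha_s)+C\varepsilon^\beta(1+L(\alpha_s)).$$
Taking expectations gives $v(x)\le\mathcal V+C\varepsilon^\beta$.

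**Optimality for $p\ge2$.** Take $\Omega=(0,1)$, $F(x)=x$ and the starting point ε. Every admissible control satisfies
$$c\varepsilon^\beta=E|M_{s+h}-M_s|\le EX_s+EX_{s+h}+E\int_s^{s+h}|\alpha| .\tag{17}$$
Integrating against $e^{-s}$ gives $c\varepsilon^\beta\le C\mathcal V+Ch\mathcal V^{1/k}$. Since $k=j$, this forces $\mathcal V\ge c\varepsilon^\beta$. On the other hand $v(\varepsilon)\le\varepsilon$.

**Optimality for $p<2$.** Take $\Omega\subset\{x_2>0\}\subset\mathbb R^2$ with $[0,1]\times\{0\}\subset\partial\Omega$, and $F=x_2+(1-x_1)_+$.

Let $\gamma_1$ solve the unconstrained one-dimensional problem from $0$ with running cost $L+(1-x_1)_+$, and let $v_1$ be its value. By truncation, $\gamma_1$ stays in $[0,1]$, so $v(0,0)\le v_1$. Near $s=0$ its Euler–Lagrange equation is $(e^{-s}L'(\dot\gamma_1))'=-e^{-s}$. Since $\gamma_1\ge0$, this forces $\dot\gamma_1\ge c>0$ on some $[0,s_0]$.

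Put $\gamma=(\gamma_1,0)$. Since $k>2$, on $[0,s_0]$ we have
$$L(\dot\gamma+\xi)\ge L(\dot\gamma)+\nabla L(\dot\gamma)\cdot\xi+c|\xi|^2.$$
Use this there, and convexity at later times. Jensen's inequality and the first-order optimality of $\gamma_1$, tested against the path $EX^1$, then show that every control from $(0,\varepsilon)$ satisfies
$$\mathcal V\ge v_1+c\,E\int_0^{s_0}\big(X^2_s+|\alpha^2_s|^2\big)ds,$$
where the superscripts on $X$ and $\alpha$ denote coordinates.

Integrate (17), for the second coordinate, over $[0,s_0-h]$. As before, the last expectation is at least $c\varepsilon^{2/3}$. Since $v(0,\varepsilon)\le v_1+C\varepsilon$, the exponent $2/3$ is optimal. ∎
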